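\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}[theorem]

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\pw}{\mathcal P(\omega)}
\newcommand{\pwf}{\mathcal P(\omega)/\mathrm{fin}}
\newcommand{\B}{\mathbb B}
\newcommand{\sd}{\mathbin{\triangle}}

\title{Automorphisms of $\mathcal P(\omega)/\mbox{fin}$ and random reals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that after at least $\aleph_2$ random reals are added to an
arbitrary model of ZFC, every automorphism of $\pwf$ is trivial.
The triviality of all automorphisms is therefore compatible with
every possible value of $\mathfrak c$ other than $\aleph_1$, singular
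values included. It also follows from the existence of a countably
additive extension of Lebesgue measure to all sets of reals.
\end{abstract}

\maketitle

\section{Introduction}

An automorphism of the Boolean algebra $\pwf$ is called trivial when
it comes from a bijection between two cofinite subsets of $\omega$.
Whether there are any others is independent of ZFC. There are under
CH, by W.~Rudin \cite{Rudin}, and there are none in a model
constructed by Shelah \cite{Shelah}. Shelah's conclusion was later
derived from PFA by Shelah and Stepr\=ans \cite{ShSt88}, from OCA and
MA by Veli\v ckovi\'c \cite{Vel93}, and from OCA alone by De Bondt,
Farah and Vignati \cite{DFV}. Farah and Shelah \cite{FaSh} obtained it
together with $\mathfrak d=\aleph_1$ and $\mathfrak c=\aleph_2$ by
iterating creature forcings and random reals.
Models with $\mathfrak c>\aleph_2$ are due to Dow \cite{Dow}. Given a
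regular $\kappa>\omega_1$, GCH below $\kappa$, and $\diamondsuit$ on the
ordinals of cofinality $\omega_1$ in $\kappa$, he builds a finite
support ccc iteration forcing that $\mathfrak c=\kappa$ and all
automorphisms are trivial. In the other direction, non-trivial
automorphisms exist after adding $\aleph_2$ Cohen reals to a model of
CH \cite{ShSt89}, in many larger Cohen models \cite{BD2}, and in the
Laver, Mathias, Miller, Sacks and Silver models \cite{ShSt15,BD1}.
Brian and Dow \cite{BD1} ask in which of the familiar models, and
under which familiar axioms, all automorphisms are trivial.

We show that this is so in the random model. In fact
\emph{adding $\kappa\geq\aleph_2$ random reals to any ground model
makes all automorphisms of $\pwf$ trivial} (Theorem \ref{main}).
No regularity, cardinal arithmetic or guessing principle is assumed.
The bound $\aleph_2$ is optimal, since $\aleph_1$ random reals preserve
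CH, but we also prove that $\aleph_1$ random reals suffice if
$\mathfrak b>\aleph_1$ in the ground model. It follows that all
automorphisms can be trivial with $\mathfrak c=\aleph_{\omega_1}$. More
generally, the failure of CH is the only restriction that this
statement places on the function $\theta\mapsto2^\theta$ and on the
cardinals $\mathfrak b$ and $\mathfrak d$ (Corollary \ref{values}).
It also follows that all automorphisms are trivial if $\mathfrak c$ is
real-valued measurable (Corollary \ref{rvm}). The revised version of
\cite{Dow} obtains Martin's Axiom in addition, and that axiom fails
in our models.

Here is the plan. Given a name $\dot\Phi$ for an automorphism, we
translate one of the random reals and evaluate $\dot\Phi$ again. This
gives a second automorphism in the same extension. Any one subset of
$\omega$ detects the change for only countably many choices of the
coordinate. The probabilistic argument of Section \ref{diagonals},
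which is the main new ingredient, lets us conclude that for some
coordinate there is no change at all. Averaging over that coordinate
produces a Borel lifting. Random reals were used earlier by Farah and
Shelah \cite{FaSh} to obtain a definable lifting from local ones, the
local liftings being supplied by their creature forcing. We finish, as
is customary, with Veli\v ckovi\'c's theorem \cite{Vel86} on Borel
liftings.

If $\Theta$ is an automorphism and $x\subseteq\omega$, then $\Theta(x)$
stands for any representative of the image of the class of $x$. We say
that $\Theta$ \emph{fixes} $x$ if $\Theta(x)=^*x$, and that it fixes a
function from $\omega$ into a finite set if it fixes each fiber.
We say that $\Theta$ \emph{displaces} $e$ if $e$ is infinite and
$\Theta(e)\cap e$ is finite. Every automorphism other than the identity
displaces some set. Indeed, if $\Theta(x)\neq^*x$, then, after replacing
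$x$ by its complement if necessary, $e=x\setminus\Theta(x)$ is such a set.

\section{Tools for working with random names}

Throughout, $V$ is the ground model and $\kappa$ is an uncountable
cardinal. We work in $V$ unless a generic object has been specified.
Let $\nu$ be the coin-tossing measure on $\pw$, let $\mu$ be the product
measure on $\pw^\kappa$, and let $\B_\kappa$ be the measure algebra of
$\mu$. This ccc forcing adds a generic sequence
$r=\langle r_\alpha:\alpha<\kappa\rangle$ of subsets of $\omega$.
For a condition $b$, let $\mu_b$ be $\mu$ conditioned on $b$.

We use the standard description of this extension (see
\cite{Kunen}). A name $\dot x$ for a real is identified with a Borel
function of countably many coordinates, and its value is $\dot x(r)$.
We fix such a countable set of coordinates and call it the
\emph{support} of $\dot x$. Conditions have countable supports as well.
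A Borel statement about countably many such names is forced by $b$
exactly when it holds $\mu_b$-almost everywhere. For $\alpha<\kappa$ put
\[ W_\alpha=V[r\restriction(\kappa\setminus\{\alpha\})]. \]
The reals of $W_\alpha$ are the values of the names whose support omits
$\alpha$, and $r_\alpha$ is random over $W_\alpha$. When no condition is
mentioned, ``forced'' means forced by $1$.

\begin{proposition}\label{bounding}
For each name $\dot f$ for an element of $\omega^\omega$ there is a
$k\in\omega^\omega$ such that $\dot f\leq^*k$ is forced.
\end{proposition}

\begin{proof}
Choose $k(n)$ with $\mu(\dot f(n)>k(n))<2^{-n}$ and apply the
Borel--Cantelli lemma.
\end{proof}

\begin{definition}
A \emph{grid} is a partition
$\mathcal C=\langle C_{n,m}:n,m\in\omega\rangle$ of $\omega$ into
infinite sets, called \emph{cells}. Its \emph{rows} and its
\emph{diagonals} are the sets
\[ R_n=\bigcup_{m}C_{n,m}\quad(n\in\omega),\qquad
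   D_g=\bigcup_n C_{n,g(n)}\quad(g\in\omega^\omega). \]
An automorphism \emph{fixes} $\mathcal C$ if it fixes every cell and
every row. A subset of $\omega$ is \emph{$\mathcal C$-large} if it has
infinite intersection with every cell. It is \emph{$g$-null} if it
meets $C_{n,g(n)}$ for only finitely many $n$.
\end{definition}

\begin{proposition}\label{gnull}
If an automorphism $\Theta$ fixes $\mathcal C$ and $D_g$, then $x$ is
$g$-null if and only if $\Theta(x)$ is $g$-null.
\end{proposition}

\begin{proof}
A set $x$ is $g$-null exactly when $x\cap D_g$ is almost contained in a
finite union of cells.
\end{proof}

For $\gamma<\kappa$ fix a name $\dot{\mathcal C}^\gamma$, with support
$\{\gamma\}$, for a grid in which the integers are assigned to cells
independently, each going to the cell with index $(n,m)$ with
probability $2^{-n-m-2}$.

\begin{proposition}\label{randomgrid}
If $\dot e$ is a name for a subset of $\omega$ whose support omits
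$\gamma$, then it is forced that $\dot e$ is either finite or
$\dot{\mathcal C}^\gamma$-large.
\end{proposition}

\begin{proof}
Any fixed infinite set is almost surely $\dot{\mathcal C}^\gamma$-large,
and $\dot e$ is independent of $\dot{\mathcal C}^\gamma$.
\end{proof}

The next definition expresses that an automorphism fixes enough
colorings to distinguish prescribed pairs of points with high
probability.

\begin{definition}\label{separates}
Let $\dot\Theta$ and $\dot{\mathcal C}$ be names for an automorphism and
a grid, and let $b$ be a condition. Say that $\dot\Theta$
\emph{separates $\dot{\mathcal C}$ below $b$} if the following holds.
Whenever $n\in\omega$, $\varepsilon>0$, and $\dot p_m,\dot q_m$
($m\in\omega$) are names forced by $b$ to be two distinct points of
$\dot C_{n,m}$, there are a finite set $K$ and a name $\dot a$ for a
function from $\omega$ to $K$ such that
\begin{enumerate}
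\item $b$ forces that $\dot\Theta$ fixes $\dot a$, and
\item $\mu_b\bigl(\dot a(\dot p_m)=\dot a(\dot q_m)\bigr)<\varepsilon$
for all but finitely many $m$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{fresh}
Suppose that, for uncountably many $\beta<\kappa$, it is forced that
$\dot\Theta$ fixes $\dot r_\beta$. Then $\dot\Theta$ separates every
$\dot{\mathcal C}$ below every condition.
\end{lemma}

\begin{proof}
Let $b$, $\varepsilon$ and the $\dot p_m,\dot q_m$ be given, and take $t$
with $2^{-t}<\varepsilon$. Choose distinct $\beta_0,\dots,\beta_{t-1}$ as
in the hypothesis and outside the supports of $b$ and of all the
$\dot p_m,\dot q_m$. Put $\dot a(i)=\{l<t:i\in\dot r_{\beta_l}\}$. The
fibers of $\dot a$ are Boolean combinations of the $\dot r_{\beta_l}$,
so they are fixed. By independence, the probability in (2) is $2^{-t}$
for every $m$.
\end{proof}

The one result about automorphisms that the proof quotes is the
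following.

\begin{proposition}[Veli\v ckovi\'c \cite{Vel86}]\label{borel}
Let $\Phi$ be an automorphism of $\pwf$. If there is a Borel function
$F:\pw\to\pw$ with $F(x)=^*\Phi(x)$ for all $x$, then $\Phi$ is trivial.
\end{proposition}

\section{Bounding the fixed diagonals}\label{diagonals}

This section contains the main lemma. From a displaced set we
manufacture a set $X$ that meets all but finitely many cells of each
row, and yet is $g$-null for each ground model function $g$ whose
diagonal is fixed. All such $g$ then have a common bound.

\begin{lemma}\label{mainlemma}
Suppose that $b$ forces that the automorphism $\dot\Theta$ fixes the
grid $\dot{\mathcal C}$ and displaces a $\dot{\mathcal C}$-large set
$\dot e$. Suppose also that $\dot\Theta$ separates $\dot{\mathcal C}$
below $b$. Then there is a $k\in\omega^\omega$ such that, for every
$g\in\omega^\omega$ with $g\not\leq^*k$, the condition $b$ forces that
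$\dot\Theta$ does not fix $\dot D_g$.
\end{lemma}

\begin{proof}
We omit the dots on names in this proof. Statements about names are
understood to be forced by $b$, names are chosen by the maximal
principle, and probabilities refer to $\mu_b$.

We first work in a single row $R_n$. By recursion on $j<8^n$ we choose
a finite set $K_j$ and an integer $\ell_j$, both in $V$, and names
$x_j,y_j,p_j,q_j,a_j,c_j,d_j$ with these properties:
\begin{enumerate}
\item $p_j(m)\in e\cap C_{n,m}$ for all $m$, and
$x_j=\{p_j(m):m\in\omega\}$;
\item $y_j\subseteq R_n\setminus e$ and $y_j=^*\Theta(x_j)$;
\item $q_j(m)\in C_{n,m}\setminus\{p_j(m)\}$ for all $m$, and
$q_j(m)\in y_j$ whenever $y_j$ meets $C_{n,m}$;
\item $a_j:\omega\to K_j$ is fixed by $\Theta$, and for each
$m\geq\ell_j$ the probability that $a_j(p_j(m))=a_j(q_j(m))$ is less
than $16^{-n}$;
\item $c_j:R_n\to K_j$ has the constant value $a_j(p_j(m))$ on
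$C_{n,m}$;
\item $d_j:R_n\to K_j$ and $d_j^{-1}(t)=^*\Theta(c_j^{-1}(t))$ for all
$t\in K_j$;
\item on the set $y_j$ we have $d_j=a_j$, and $d_i=c_i$ for all $i<j$.
\end{enumerate}
Suppose the choices have been made for all $i<j$, and let
\[ E=\{q\in R_n: d_i(q)\neq c_i(q)\text{ for some }i<j\}. \]
If $c_i$ has the value $t$ on $C_{n,m}$, then
$C_{n,m}=^*\Theta(C_{n,m})\subseteq^*d_i^{-1}(t)$. Thus $E$ has finite
intersection with every cell. Since the cells are fixed, the same is
true of $\Theta^{-1}(E)$. As $e$ is $\mathcal C$-large, we may define
\[ p_j(m)=\min\bigl((e\cap C_{n,m})\setminus\Theta^{-1}(E)\bigr), \]
and this determines $x_j$. The set $\Theta(x_j)$ is almost contained in
$R_n$ and almost disjoint from both $e$ and $E$. Hence
\[ y_j=(\Theta(x_j)\cap R_n)\setminus(e\cup E) \]
satisfies (2) and the second half of (7). Since $p_j(m)\notin y_j$, we
can choose $q_j$ as in (3). Definition \ref{separates} now provides
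$K_j$, $a_j$ and $\ell_j$ as in (4), and (5) defines $c_j$. The images of
the fibers of $c_j$ partition $R_n$ modulo finite sets, so there is a
$d_j$ satisfying (6). Finally,
$x_j\cap c_j^{-1}(t)=x_j\cap a_j^{-1}(t)$ for each $t\in K_j$. Applying
$\Theta$ gives
\[ y_j\cap d_j^{-1}(t)=^*y_j\cap a_j^{-1}(t). \]
A change of finitely many values of $d_j$ therefore secures the first
half of (7). This finishes the recursion.

Carry this out in every row, and write $x^n_j$ and $y^n_j$ for the sets
obtained in row $n$. For that row put
$\ell(n)=\max_{j<8^n}\ell_j$ and $K(n)=\prod_{j<8^n}K_j$. Let
$c^n,d^n:R_n\to K(n)$ be the functions whose coordinates are the $c_j$
and the $d_j$ respectively. The function $c^n$ is constant on each cell
of the row, and (6) gives
\begin{equation}\label{transport}
\Theta\bigl((c^n)^{-1}(S)\bigr)=^*(d^n)^{-1}(S)
\qquad\text{for all }S\subseteq K(n).
\end{equation}
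Call $C_{n,m}$ \emph{heavy} if it meets $y^n_j$ for at least $4^n$
values of $j$.

\begin{claim}\label{colors}
For $m\geq\ell(n)$, the probability that $C_{n,m}$ is heavy and $d^n$
takes fewer than $4^n$ values on it is at most $2^{-n}$.
\end{claim}

\noindent
By (4), outside an event of probability at most $8^n16^{-n}=2^{-n}$ we
have $a_i(p_i(m))\neq a_i(q_i(m))$ for all $i<8^n$. Assume this, and let
$i<j$ be such that $y^n_i$ and $y^n_j$ both meet $C_{n,m}$. By (3), (5)
and (7),
\[ d_i(q_i(m))=a_i(q_i(m))\neq a_i(p_i(m))=c_i(q_j(m))=d_i(q_j(m)). \]
So the values $d^n(q_j(m))$, for those $j$ such that $y^n_j$ meets the
cell, are pairwise distinct. The claim follows.

\medskip

Only countably many names for reals have been used so far. Choose a
coordinate $\beta$ outside all of their supports and outside the
support of $b$. From the digits of $r_\beta$ define names $S_n$ and
$j_n$, for $n\in\omega$, distributed as follows. Each element of $K(n)$
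belongs to $S_n$ with probability $2^{-n}$, independently of the
others, and $j_n$ is uniform on $\{0,\dots,8^n-1\}$. These random
variables are independent of all the earlier ones. Let
\[ Z=\bigcup_n(c^n)^{-1}(S_n),\qquad
   Z'=\bigcup_n(d^n)^{-1}(S_n),\qquad
   Y=\bigcup_n y^n_{j_n}. \]
Call $C_{n,m}$ \emph{exceptional} if $m\geq\ell(n)$ and $C_{n,m}$ meets
$Y$ but does not meet $Z'$.

\begin{claim}\label{small}
For each $g\in\omega^\omega\cap V$, the condition $b$ forces that $Z$ is
$g$-null and that $C_{n,g(n)}$ is exceptional for only finitely many $n$.
\end{claim}

\noindent
Fix $n$ and $m$. Since $c^n$ is constant on $C_{n,m}$, this cell meets
$Z$ with probability $2^{-n}$. If the cell is exceptional, then
$m\geq\ell(n)$ and one of three events occurs.
\begin{itemize}
\item The cell is not heavy and meets $y^n_{j_n}$. By the independence
of $j_n$, this has probability at most $4^n/8^n=2^{-n}$.
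\item The cell is heavy and $d^n$ takes fewer than $4^n$ values on it.
By Claim \ref{colors}, this has probability at most $2^{-n}$.
\item The function $d^n$ takes at least $4^n$ values on the cell, and
none of them is in $S_n$. By the independence of $S_n$, this has
probability at most $(1-2^{-n})^{4^n}\leq\exp(-2^n)\leq2^{-n}$.
\end{itemize}
These bounds do not depend on $m$. The claim follows by taking
$m=g(n)$ and applying the Borel--Cantelli lemma.

\medskip

Fix a name for $\Theta(Z)$. Since the rows are fixed,
\eqref{transport} shows that $\Theta(Z)\cap R_n=^*Z'\cap R_n$ for every
$n$. There is thus a name $u$ for a function such that
$u(n)\geq\ell(n)$ for all $n$, and such that the set
\[ U=\bigcup\{C_{n,m}:n\in\omega,\ m\geq u(n)\} \]
satisfies
\begin{equation}\label{agree}
\Theta(Z)\cap U=Z'\cap U.
\end{equation}
Let $X$ be a name for $\Theta^{-1}(Y\cap U)$. Each $x^n_j$ has finite
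intersection with every cell, and so the same holds for $y^n_j$. As
$R_n\setminus U$ is a finite union of cells, we get
$Y\cap U\cap R_n=^*y^n_{j_n}$, and consequently
$X\cap R_n=^*x^n_{j_n}$. By (1), there is a name $v$ for a function
such that
\begin{equation}\label{meets}
X\cap C_{n,m}\neq\emptyset\qquad\text{whenever }m\geq v(n).
\end{equation}
By Proposition \ref{bounding}, choose $k\in V$ with $v\leq^*k$.

To see that $k$ works, let $g\in\omega^\omega\cap V$, and suppose that
$\Theta$ fixes $D_g$ in some extension by a generic filter containing
$b$. We argue in that extension. By Claim \ref{small} and Proposition
\ref{gnull}, $\Theta(Z)$ is $g$-null. By \eqref{agree}, so is $Z'\cap U$.
A cell that meets $Y\cap U$ and misses $Z'\cap U$ is exceptional, so
Claim \ref{small} shows that $Y\cap U$ is $g$-null. By Proposition
\ref{gnull} again, $X$ is $g$-null. Now \eqref{meets} implies that
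$g(n)<v(n)$ for all but finitely many $n$. Hence $g\leq^*k$.
\end{proof}

\section{Translating one random real}

In this section we assume that $\kappa\geq\omega_2$, or else that
$\kappa=\omega_1<\mathfrak b$. Put $\lambda=\min(\kappa,\omega_2)$.

\begin{lemma}\label{family}
Let $\langle\dot\Theta_\xi:\xi<\lambda\rangle$ be names for
automorphisms. Suppose that, for each name $\dot x$ for a subset of
$\omega$, all but countably many of the $\dot\Theta_\xi$ are forced to
fix $\dot x$. Then some $\dot\Theta_\xi$ is forced to be the identity.
\end{lemma}

\begin{proof}
Suppose not. For each $\xi$ choose a condition $b_\xi$ and a name
$\dot e_\xi$ for an infinite set such that $b_\xi$ forces that
$\dot\Theta_\xi$ displaces $\dot e_\xi$. We will find a single
$\dot{\mathcal C}$ such that the hypotheses of Lemma \ref{mainlemma}
hold for $b_\xi,\dot\Theta_\xi,\dot{\mathcal C},\dot e_\xi$ for
$\lambda$ many $\xi$.

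Let us see first that this suffices. For each such $\xi$, Lemma
\ref{mainlemma} gives a function $k_\xi$. There is a $g$ with
$g\not\leq^*k_\xi$ for uncountably many of these $\xi$. If
$\mathfrak b>\omega_1$, take a $g$ that eventually exceeds each of
$\aleph_1$ many of the $k_\xi$. If $\mathfrak b=\omega_1$, then
$\lambda=\omega_2$. Each $k_\xi$ fails to dominate some member of a fixed
unbounded family of size $\aleph_1$, and one member $g$ serves for
$\aleph_2$ many $\xi$. In either case uncountably many $\dot\Theta_\xi$
are not forced to fix $\dot D_g$, contrary to the hypothesis.

\medskip

\emph{Case 1: $\kappa\geq\omega_2$.}
After discarding at most $\aleph_1$ indices, we may assume that every
$\dot\Theta_\xi$ is forced to fix $\dot r_\gamma$ and
$\dot{\mathcal C}^\gamma$ for all $\gamma<\omega_1$. Some
$\gamma<\omega_1$ lies outside the support of $\dot e_\xi$ for $\aleph_2$
many $\xi$. By Proposition \ref{randomgrid} and Lemma \ref{fresh},
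$\dot{\mathcal C}^\gamma$ is as required.

\medskip

\emph{Case 2: $\kappa=\omega_1<\mathfrak b$.}
Apply Proposition \ref{bounding} to the names for the functions
$i\mapsto\min(\dot e_\xi\setminus i)$, and take a common bound. This
yields a partition of $\omega$ into finite intervals such that each
$\dot e_\xi$ is forced to meet all but finitely many of them. Let
$\mathcal C\in V$ be a grid each of whose cells is a union of infinitely
many of these intervals. Every $\dot e_\xi$ is forced to be
$\mathcal C$-large, and all but countably many $\dot\Theta_\xi$ are forced
to fix $\mathcal C$. It remains to show that $\dot\Theta_\xi$ separates
$\mathcal C$ below $b_\xi$ for all but countably many $\xi$.

Otherwise there are $n\in\omega$, a rational $\varepsilon>0$ and an
uncountable $I\subseteq\omega_1$ such that, for each $\xi\in I$,
Definition \ref{separates} fails for $n$, $\varepsilon$ and some names
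$\dot p^\xi_m,\dot q^\xi_m$ ($m\in\omega$). Take a finite set $K$ with
$1/|K|<\varepsilon$. Let $\dot a_i$, for $i\in\omega$, be names for
functions from $\omega$ to $K$ such that the values $\dot a_i(p)$, for
$i,p\in\omega$, are independent and uniformly distributed.

For distinct integers $p$ and $q$, the events
$A_i=\{\dot a_i(p)=\dot a_i(q)\}$ are independent and have measure
$1/|K|$. The functions $1_{A_i}-1/|K|$ are then bounded and orthogonal,
so Bessel's inequality gives $\mu(A_i\cap B)\to\mu(B)/|K|$ for every
measurable $B$. Take
$B=b_\xi\cap\{\dot p^\xi_m=p,\ \dot q^\xi_m=q\}$ and sum over $(p,q)$. By
dominated convergence,
\[ \lim_{i\to\infty}\mu_{b_\xi}\bigl(\dot a_i(\dot p^\xi_m)
   =\dot a_i(\dot q^\xi_m)\bigr)=1/|K|. \]
Choose $t_\xi(m)$ so that this probability is less than $\varepsilon$ for
all $i\geq t_\xi(m)$. Then choose $t\in\omega^\omega$ with
$t_\xi\leq^*t$ for all $\xi\in I$. Let $\dot a$ agree with
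$\dot a_{t(m)}$ on $C_{n,m}$ for each $m$, and be constant off $R_n$. This
name satisfies (2) of Definition \ref{separates} for every $\xi\in I$.
By the hypothesis of the lemma, it satisfies (1) for all but countably
many $\xi$. This contradicts the choice of $I$.
\end{proof}

\begin{definition}
Let $\dot a$ be a name for a subset of $\omega$ whose support omits
$\alpha$. The \emph{translation at $\alpha$} by $\dot a$ is the map $T$
on $\pw^\kappa$ that replaces the coordinate $z_\alpha$ of a point $z$
by $z_\alpha\sd\dot a(z)$ and leaves the other coordinates unchanged.
\end{definition}

By Fubini's theorem, $T$ is a measure preserving involution, so it
induces an automorphism of $\B_\kappa$. Thus, if $r$ is generic, then
$T(r)$ is generic and $V[T(r)]=V[r]$. Write $\dot\Phi[r]$ for the value
of an arbitrary name $\dot\Phi$ at $r$. The induced automorphism of
$\B_\kappa$ carries $\dot\Phi$ to a name $\dot\Phi^T$ with
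$\dot\Phi^T[r]=\dot\Phi[T(r)]$. If $\dot\Phi$ is forced to be an
automorphism of $\pwf$, then so is $\dot\Phi^T$.

\begin{definition}
A coordinate $\alpha$ is \emph{inert} for $\dot\Phi$ if
$\dot\Phi^T=\dot\Phi$ is forced for every translation $T$ at $\alpha$.
\end{definition}

\begin{lemma}\label{inert}
Every name $\dot\Phi$ for an automorphism has an inert coordinate.
\end{lemma}

\begin{proof}
If not, choose for each $\alpha<\lambda$ a translation $T_\alpha$ at
$\alpha$ such that
$\dot\Theta_\alpha=\dot\Phi^{-1}\circ\dot\Phi^{T_\alpha}$ is not forced to
be the identity. Given a name $\dot x$ for a subset of $\omega$, let
$\dot y$ be a name for $\dot\Phi(\dot x)$. If $\alpha$ is outside the
supports of $\dot x$ and $\dot y$, then these two names have the same
values at $T_\alpha(r)$ as at $r$. For such $\alpha$ it is forced that
$\dot\Phi^{T_\alpha}(\dot x)=^*\dot y$, and hence that
$\dot\Theta_\alpha$ fixes $\dot x$. This contradicts Lemma \ref{family}.
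\end{proof}

\begin{lemma}\label{trivialonW}
Let $\dot\Phi$ be a name for an automorphism and let $\alpha$ be inert
for $\dot\Phi$. It is forced that there is a bijection $h$ between
cofinite subsets of $\omega$ such that $\dot\Phi(x)=^*h[x]$ for all
$x\in\pw\cap W_\alpha$.
\end{lemma}

\begin{proof}
Let $r$ be generic, and write $W=W_\alpha$, $s=r_\alpha$ and
$\Phi=\dot\Phi[r]$. For $z\subseteq\omega$, let $r^z$ be the result of
replacing the $\alpha$th term of $r$ by $z$. If $a\in\pw\cap W$, then
$r^{s\sd a}=T(r)$ for some translation $T$ at $\alpha$. Hence
$r^{s\sd a}$ is generic and
\begin{equation}\label{same}
\dot\Phi[r^{s\sd a}]=\Phi\qquad\text{for all }a\in\pw\cap W.
\end{equation}
For each name $\dot y$ for a subset of $\omega$, the map
$z\mapsto\dot y(r^z)$ is a Borel function coded in $W$.

\begin{claim}\label{zeroone}
If $A\subseteq\pw$ is a Borel set coded in $W$, and $s\sd u\in A$ for
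every finite $u$, then $\nu(A)=1$.
\end{claim}

\noindent
The set of those $z$ all of whose finite modifications lie in $A$ is
Borel and coded in $W$. It contains the random real $s$, so it is not
null. By the zero-one law it has measure one.

\begin{claim}\label{invariant}
If $x\in\pw\cap W$, then $\Phi(x)$ and $\Phi^{-1}(x)$ have
representatives in $W$.
\end{claim}

\noindent
Take a name $\dot x$ for $x$ whose support omits $\alpha$, and a name
$\dot y$ for $\dot\Phi(\dot x)$. Put $H(z)=\dot y(r^z)$. By \eqref{same},
$H(s\sd a)=^*\Phi(x)$ for all $a\in\pw\cap W$. In particular
$H(s\sd u\sd a)=^*H(s\sd u)$ for all such $a$ and all finite $u$. By
Claim \ref{zeroone}, the following is true in $W$: for every
$a\subseteq\omega$ we have $H(z\sd a)=^*H(z)$ for almost every $z$.
Fubini's theorem in $W$ gives a $z_0\in W$ such that
$H(z_0\sd a)=^*H(z_0)$ for almost every $a$. Since $\nu$ is translation
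invariant, $H(z)=^*H(z_0)$ for almost every $z$. As $s$ is random over
$W$, we get $\Phi(x)=^*H(s)=^*H(z_0)$, and $H(z_0)\in W$. The same
argument applies to $\dot\Phi^{-1}$, and this proves the claim.

\medskip

Now let $\dot y$ be a name for $\dot\Phi(\dot r_\alpha)$, and put
$f(z)=\dot y(r^z)$. By \eqref{same}, $f(s\sd a)=^*\Phi(s\sd a)$ for all
$a\in\pw\cap W$. In $W$, define a Borel function $F:\pw\to\pw$ by
\[ F(a)=\bigl\{i\in\omega:
   \nu(\{z:i\in f(z\sd a)\sd f(z)\})>\tfrac12\bigr\}. \]
Let $a\in\pw\cap W$, and use Claim \ref{invariant} to choose $y\in W$
with $y=^*\Phi(a)$. For each finite $u$,
\[ f(s\sd u\sd a)\sd f(s\sd u)=^*\Phi(s\sd u\sd a)\sd\Phi(s\sd u)=^*y. \]
By Claim \ref{zeroone}, $f(z\sd a)\sd f(z)=^*y$ for almost every $z$.
The measure of the set of $z$ for which these two sets disagree at $i$
therefore tends to $0$ as $i\to\infty$. Thus $F(a)=^*y=^*\Phi(a)$.

Together with Claim \ref{invariant}, this shows that in $W$ the Borel
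function $F$ induces an automorphism of $\pwf$, namely the restriction
of $\Phi$. Proposition \ref{borel}, applied in $W$, provides $h$.
\end{proof}

\section{Finishing the proof}

\begin{theorem}\label{main}
Let $\kappa\geq\aleph_2$ be any cardinal. Then $\B_\kappa$ forces that
every automorphism of $\pwf$ is trivial. The same holds for
$\kappa=\aleph_1$ if $\mathfrak b>\aleph_1$.
\end{theorem}

\begin{proof}
By the maximal principle, it is enough to consider a name $\dot\Phi$
that is forced by $1$ to be an automorphism. Lemma \ref{inert} gives an
inert coordinate $\alpha$. Let $\dot h$ name a bijection as in Lemma
\ref{trivialonW}, and let $\dot\Theta$ name the automorphism
$x\mapsto\dot h^{-1}[\dot\Phi(x)]$. It is forced that $\dot\Theta$ fixes
every subset of $\omega$ in $W_\alpha$. We show that $\dot\Theta$ is
forced to be the identity, so that $\dot h$ induces $\dot\Phi$.

Otherwise some condition $b$ forces that $\dot\Theta$ displaces a set
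$\dot e$. Choose $\gamma\neq\alpha$ outside the support of $\dot e$. By
Proposition \ref{randomgrid}, $b$ forces that $\dot e$ is
$\dot{\mathcal C}^\gamma$-large. The cells and rows of
$\dot{\mathcal C}^\gamma$, its diagonals $\dot D_g$ for $g\in V$, and the
sets $\dot r_\beta$ for $\beta\neq\alpha$ are all forced to lie in
$W_\alpha$, and so to be fixed by $\dot\Theta$. By Lemma \ref{fresh},
$\dot\Theta$ separates $\dot{\mathcal C}^\gamma$ below $b$. Let $k$ be
given by Lemma \ref{mainlemma}, and put $g(n)=k(n)+1$. Then $b$ forces
that $\dot D_g$ is not fixed, a contradiction.
\end{proof}

If CH holds and $\kappa\leq\aleph_1$, then CH still holds after adding
$\kappa$ random reals, so there are non-trivial automorphisms by
\cite{Rudin}. Thus $\aleph_2$ is the least number of random reals that
works over every ground model.

\begin{corollary}\label{values}
\leavevmode
\begin{enumerate}
\item If $\kappa=\kappa^{\aleph_0}\geq\aleph_2$, then there is a ccc
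extension in which $\mathfrak c=\kappa$ and every automorphism of $\pwf$
is trivial. Under GCH this applies to every $\kappa\geq\aleph_2$ of
uncountable cofinality.
\item If CH fails, then there is a ccc extension in which every
automorphism of $\pwf$ is trivial, and in which $\mathfrak b$,
$\mathfrak d$ and $2^\theta$, for every infinite $\theta$, have their
ground model values.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), force with $\B_\kappa$, which makes the continuum equal to
$\kappa^{\aleph_0}$. For (2), force with $\B_{\omega_2}$. This ccc algebra
has size $\aleph_2^{\aleph_0}=\mathfrak c$, so counting names shows that
no $2^\theta$ changes. Proposition \ref{bounding} implies that
$\mathfrak b$ and $\mathfrak d$ are preserved.
\end{proof}

Since Theorem \ref{main} asks nothing of the ground model, it can also
be applied to generic ultrapowers.

\begin{corollary}\label{rvm}
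If Lebesgue measure extends to a countably additive measure on all sets
of reals, then every automorphism of $\pwf$ is trivial. In particular,
this holds if $\mathfrak c$ is real-valued measurable.
\end{corollary}

\begin{proof}
Either hypothesis gives an uncountable cardinal $\theta$ and an
atomless $\theta$-additive probability measure defined on all subsets
of $\theta$. Let $\mathcal N$ be its null ideal. The Gitik--Shelah theorem
(\cite{GiSh}; see also \cite[\S543]{Fremlin}) says that the measure
algebra $\mathcal P(\theta)/\mathcal N$ has Maharam type at least
$\theta^+$. By Maharam's theorem, its restriction to some nonzero element
is isomorphic to $\B_\kappa$ for some $\kappa\geq\aleph_2$. Let $G$ be a
generic filter containing that element.

The ideal $\mathcal N$ is $\theta$-complete and $\aleph_1$-saturated, so
the generic ultrapower gives an elementary embedding $j:V\to M$, where
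$M$ is transitive and contains every real of $V[G]$
(see \cite[Chapter 22]{Jech}). Let $\Phi\in V$ be an automorphism. Then
$j(\Phi)$ is an automorphism of $\pwf$ in $M$, and hence in $V[G]$. By
Theorem \ref{main}, it is induced by a bijection between cofinite sets.
That bijection belongs to $M$. So $j(\Phi)$ is trivial in $M$, and by
elementarity $\Phi$ is trivial in $V$.
\end{proof}

\end{document}
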